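\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\CL}{\mathcal L}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The uniqueness threshold for forced compressible flows]{Fast sound waves and the uniqueness threshold for the forced compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of the forced isentropic Euler equations, in two or more dimensions, whose gradients are bounded in $L^q$ by a multiple of a given function $\Theta(q)$ for all finite $q\ge2$. We prove that uniqueness holds in this class if and only if $\int^\infty dq/\Theta(q)=\infty$. In particular, a gas at rest can start to move in a continuum of ways under one force, while the force and the solutions belong to $C^\alpha$ for every $\alpha<1$ and are smooth except at one point of space-time. There are no shocks, no vacuum and no loss of energy. The solutions come from an unstable vortex whose Mach number vanishes at the initial time, so that compressibility is a normally elliptic singular perturbation.
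\end{abstract}

\maketitle

\section{Introduction}

An isentropic gas with density $\rho$, velocity $u$ and pressure $p(\rho)$, driven by a body force $f$, is described by
\begin{equation}\label{E:euler}
\p_t\rho+\dv(\rho u)=0,\qquad \p_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=\rho f .
\end{equation}
A basic problem is to find how much regularity is needed for the initial value to determine the solution.

Away from vacuum, the system is locally well-posed in $H^s$ for $s>\frac d2+1$ \cite{Ka75,Ma84}, and a Lipschitz solution is unique even among bounded entropy solutions \cite{Da79,Di79}. For rough solutions in dimension $d\ge2$, convex integration shows that uniqueness fails. This is known for bounded entropy solutions \cite{DS10,CDK15}, and for continuous ones with H\"older exponent below $\frac17$ \cite{GK22}.

Much less is known in between. Solutions with H\"older exponent above $\frac13$ conserve energy \cite{FGSW17}. Uniqueness has been proved above the exponent $\frac12$, but under an additional one-sided Lipschitz condition on the velocity \cite{FGJ19}. Computations suggest that concentrated vorticity can destroy uniqueness \cite{El06,BJL21}. To our knowledge it has remained open, with or without a force, whether there is some $\alpha<1$ such that $C^\alpha$ solutions of \eqref{E:euler} are unique, or some $q<\infty$ such that $W^{1,q}$ solutions are unique.

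For the forced incompressible equations in the plane, the second question was answered in the negative by Vishik \cite{Vi18}; see also \cite{ABC24,CFMS}, and \cite{ABC22} for the Navier--Stokes equations. Given $q<\infty$, he lets an unstable vortex expand self-similarly from a point. His examples do not give solutions of \eqref{E:euler} with a common force. They have different pressures, and in a gas a change of pressure changes the density and emits sound.

In this paper we answer both questions in the negative for the forced compressible equations, and we locate the threshold exactly. Among solutions with $\|\nabla(\rho,u)\|_{L^q}\le C\Theta(q)$ for all finite $q\ge2$, uniqueness holds if and only if $\int^\infty dq/\Theta(q)$ diverges. Thus it holds for $\Theta(q)\sim q\log q$ and fails for $\Theta(q)\sim q\log^2q$. The sufficiency of the condition follows from the argument of Yudovich \cite{Yu95}. Our contribution is its necessity.

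The starting point is that a vortex of diameter $\ell$ and vorticity $\omega$ has Mach number $\ep=\ell\omega$. If the velocity is continuous, $\ep$ tends to zero with $\ell$, even though $\omega\to\infty$. In the units of the vortex, sound is then generated by $J/\ep$ with $J$ anti-self-adjoint. The classical incompressible limit \cite{KM81,Uk86} covers a bounded number of turns of the vortex, whereas we have to follow infinitely many.

Our approach comes from the work of Lu and Zeng \cite{LZ11} on normally elliptic singular perturbations
\[
\dot x=Ax+f(x,y,t,\ep),\qquad \dot y=\ep^{-1}Jy+g(x,y,t,\ep).
\]
They proved that the unstable manifold of the limit equation survives with a size independent of $\ep$. Their idea is to count the fast directions as center directions, since $e^{tJ/\ep}$ is unitary, and to combine Lyapunov--Perron integrals with averaging in time, which makes the $O(1)$ linear coupling between $x$ and $y$ small. We follow this idea, but their theorems do not apply here, for three reasons. First, they average by integrating by parts, which requires $J^{-1}$ to be bounded, while the acoustic spectrum fills the imaginary axis. We use local energy decay instead, in the spirit of \cite{Uk86}. Second, our system is quasilinear. We treat the linear problem one angular Fourier mode at a time, where transport by the vortex is a bounded operator, and we close the nonlinear argument with Grenier's high order approximations \cite{Gr00}. Third, the expansion of the vortex adds an unbounded dilation term. We make the expansion asymptotically slow, rather than self-similar, and handle it with invariant cones. This choice is also what allows us to reach the exact threshold. The unstable vortex itself is Vishik's.

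Section \ref{S:main} contains the precise statements. The averaging is carried out in Section \ref{S:avg}, and the unstable solutions are constructed in Section \ref{S:unst}. In Section \ref{S:branch} we choose the scales and return to the physical variables. The uniqueness half of the main theorem is proved in the Appendix.

\section{Framework and main results}\label{S:main}

The spatial domain is $\R^2$, or $\T^d=\R^d/\mathbb Z^d$ with $d\ge2$. We assume
\begin{enumerate}
\item[(A1)] $p\in C^\infty(0,\infty)$, $p'>0$, and $p'(1)=1$.
\end{enumerate}
The last condition only fixes the unit of time. Let $\Theta:[1,\infty)\to(0,\infty)$ be nondecreasing. A weak solution of \eqref{E:euler} on $[0,t_*]$ is called a \emph{$\Theta$-solution} if $\rho$, $1/\rho$ and $u$ are bounded, $(\rho-1,u)\in C([0,t_*],L^2)$, and
\[
\sup_{0\le t\le t_*}\ \sup_{2\le q<\infty}\frac{\|\nabla(\rho,u)(t)\|_{L^q}}{\Theta(q)}<\infty .
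\]

\begin{theorem}\label{T:main}
Assume (A1).
\begin{enumerate}
\item If $\int_1^\infty dq/\Theta(q)=\infty$ and $f\in L^1((0,t_*),L^2)$, then two $\Theta$-solutions with the same initial value coincide.
\item If $\int_1^\infty dq/\Theta(q)<\infty$, then there exist $t_*>0$, a force $f$, and $\Theta$-solutions $(\rho^\kappa,u^\kappa)$, $\kappa\in[-1,1]$, with initial value $(1,0)$, which are pairwise distinct at every $t\in(0,t_*]$.
\end{enumerate}
On $\R^2$, after extension by $f=0$ and $(\rho^\kappa,u^\kappa)=(1,0)$ to $t\le0$, the functions in (2) have the following properties.
\begin{enumerate}
\item[(a)] They are $C^\infty$ except at $(t,x)=(0,0)$, and $f$, $\rho^\kappa-1$ and $u^\kappa$ vanish for $|x|\ge2t$.
\item[(b)] For each of the spaces $E=W^{1,q}$ with $2\le q<\infty$, $E=C^\alpha$ with $0<\alpha<1$, and $E=H^s$ with $0\le s<2$,
\[
f\in C^\infty((-\infty,t_*],E),\qquad (\rho^\kappa-1,u^\kappa)\in C((-\infty,t_*],E).
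\]
\item[(c)] With $\mathcal E=\frac12\rho|u|^2+\rho\int_1^\rho p(r)r^{-2}dr$, every solution satisfies $\p_t\mathcal E+\dv((\mathcal E+p)u)=\rho f\cdot u$ in distributions.
\end{enumerate}
On $\T^d$ one takes the same functions, periodized and independent of $x_3,\dots,x_d$.
\end{theorem}

This decides the question in the usual scales of spaces, including their endpoints.

\begin{cor}
Consider weak solutions on $\T^d$ which are continuous in time with values in $L^2$, and for which $\rho$, $1/\rho$ and $u$ are bounded. Let $E$ be $C^{0,\alpha}$ with $0<\alpha\le1$, or $W^{1,q}$ with $2\le q\le\infty$, or, when $d=2$, $H^s$ with $s\ge0$. Uniqueness holds in $L^\infty_tE$ for all $f\in C^\infty_tE$ if and only if $\alpha=1$, $q=\infty$, or $s\ge2$, respectively.
\end{cor}

Indeed, the positive cases follow from (1) with $\Theta(q)=q$, since $\|h\|_{L^q(\T^2)}\le Cq\|h\|_{H^1}$. The negative cases follow from (2) and (b).

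\begin{rem}
As in \cite{Vi18}, the force is part of the construction, and we make no claim of non-uniqueness for $f=0$. By (c), the examples also solve the full Euler system with constant specific entropy. Neither an energy inequality nor a criterion based on entropy production distinguishes among them.
\end{rem}

From now on, except in the Appendix, we work on $\R^2$. For an integer $s\ge0$ we use the norm $\|W\|_s^2=\sum_{|\beta|\le s}\|\p^\beta W\|_{L^2}^2$ and its inner product $\langle\cdot,\cdot\rangle_s$. We write $H^\infty=\bigcap_sH^s$ and $y^\perp=(-y_2,y_1)$. Constants $C$ may change from line to line and never depend on time.

\medskip
\noindent{\bf The vortex.} We use Vishik's instability theorem \cite{Vi18} in the compactly supported form proved in \cite[Section 2]{ABC22} and, by another method, in \cite{CFMS}.

\begin{theorem}[\cite{Vi18,ABC22,CFMS}]\label{T:V}
There exist a vector field $U(y)=A(|y|)y^\perp\in C_c^\infty(\R^2,\R^2)$, with vorticity $\Omega=\curl U$, and an integer $m_*\ge2$, such that the operator
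\[
\eta\mapsto-U\cdot\nabla\eta-(\nabla^\perp\Delta^{-1}\eta)\cdot\nabla\Omega
\]
on the $m_*$-fold rotationally symmetric functions in $L^2(\R^2)$ has an eigenvalue with positive real part.
\end{theorem}

We fix this $U$. Since $r\mapsto U_2(r,0)$ is smooth and odd, $A(|y|)$ is smooth.

\medskip
\noindent{\bf The singular perturbation form.} Put $\sigma=\int_1^\rho\sqrt{p'(r)}\,r^{-1}dr$ and $c(\sigma)=\sqrt{p'(\rho)}$, so that $c(0)=1$. For $w=(\sigma,u)$, system \eqref{E:euler} becomes the symmetric hyperbolic system
\begin{equation}\label{E:sym}
\p_tw+u\cdot\nabla w=c(\sigma)Jw+(0,f),\qquad J(\sigma,u)=-(\dv u,\nabla\sigma).
\end{equation}
The operator $J$ is anti-self-adjoint on every $H^s$. Let $\Pi$ be the orthogonal projection onto its kernel $\{(0,u):\dv u=0\}$. Our solutions will have small $\sigma$. In their construction we therefore modify $c$ away from $0$, so that it is smooth on $\R$ and constant outside a compact set.

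Let $\ell(\tau)$ and $\ep(\tau)$ be the size and the Mach number of the vortex. We assume
\begin{enumerate}
\item[(A2)] $\ell$ and $\ep$ are smooth and positive on $(-\infty,0]$, and the functions $\ep$, $\delta=\p_\tau\log\ell$ and $\delta_1=\p_\tau\log\ep$ tend to $0$ as $\tau\to-\infty$.
\end{enumerate}
The physical time is related to $\tau$ by $dt=(\ell/\ep)\,d\tau$. Define
\begin{equation}\label{E:force}
\bar u(t,x)=\ep\,U(x/\ell),\qquad f=\p_t\bar u+\bar u\cdot\nabla\bar u .
\end{equation}
As $\dv\bar u=0$, the pair $(0,\bar u)$ solves \eqref{E:sym}. We look for other solutions in the form
\begin{equation}\label{E:ansatz}
w=(0,\bar u)+\wt w,\qquad \wt w(t,x)=\ep\,W(\tau,y),\qquad y=x/\ell,\qquad W=(Q,V).
\end{equation}
Substitution gives
\begin{equation}\label{E:W}
\p_\tau W=\frac J\ep W+\delta\,y\cdot\nabla W-\delta_1W+BW+N(\tau,W),
\end{equation}
where
\begin{gather*}
BW=-U\cdot\nabla W-(0,V\cdot\nabla U),\\
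N(\tau,W)=-V\cdot\nabla W+g(\tau,Q)JW,\qquad g(\tau,Q)=\frac{c(\ep Q)-1}{\ep}.
\end{gather*}
Here $g(\tau,0)=0$, and $\p_Q^kg$ is bounded uniformly in $\tau$ for each $k\ge1$. The terms containing $\delta$ and $\delta_1$ only record the change of variables. Equation \eqref{E:W} and its linearization are always understood through \eqref{E:ansatz}, so no decay of $y\cdot\nabla W$ is required.

\begin{theorem}\label{T:unst}
Assume (A1) and (A2). There exist $0<\mu<\mu'<2\mu$, $\tau_*\le0$, a real function $W_1$, and real solutions $W^\kappa\in C((-\infty,\tau_*],H^\infty)$ of \eqref{E:W}, $\kappa\in[-1,1]$, such that for every $s$ and all $\tau\le\tau_*$,
\[
\|W_1(\tau)\|_s\le C_se^{\mu\tau},\quad \|W_1(\tau)\|_1\ge C^{-1}e^{\mu'\tau},\quad \|W^\kappa(\tau)-\kappa W_1(\tau)\|_s\le C_se^{2\mu\tau}.
\]
\end{theorem}

No rate of convergence is assumed in (A2). In fact $\ep$ decays more slowly than any exponential in $\tau$, so compressibility cannot be moved into the error term and has to be kept in the linear problem.

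\section{The linearized flow on bounded time intervals}\label{S:avg}

Rotations act on pairs $W=(Q,V)$ with generator $\mathcal RW=\p_\theta W-(0,V^\perp)$, where $\p_\theta=y^\perp\cdot\nabla$. For $m\in\mathbb Z$ let
\[
X^s_m=\{W\in H^s(\R^2,\mathbb C^3):\mathcal RW=imW\}.
\]
The operators $e^{rJ}$, $\Pi$, $B$ and the dilations $D_bW=W(\cdot/b)$ commute with rotations. Since $U\cdot\nabla=A\p_\theta$, we have
\begin{equation}\label{E:Bm}
BW=-imAW-(0,AV^\perp+V\cdot\nabla U)\qquad\text{for }W\in X_m^s .
\end{equation}
Thus $B$ acts on $X^s_m$ as multiplication by a smooth compactly supported matrix. In particular the linearized incompressible Euler operator $\CL=\Pi B$ is bounded on $\Pi X^s_m$.

Consider \eqref{E:W} with $N$ deleted. To freeze the scales at a time $\tau_0$, put
\[
b=\frac{\ell(\tau)}{\ell(\tau_0)},\qquad h=\frac{\ep(\tau)}{\ep(\tau_0)},\qquad Z=hD_bW .
\]
Since $D_bJ=bJD_b$, the equation becomes
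\begin{equation}\label{E:Z}
\p_\tau Z=\frac b\ep JZ+B_bZ,
\end{equation}
where $B_b$ is $B$ with $U$ replaced by $bU(\cdot/b)$. By \eqref{E:Bm}, $B_b$ depends continuously on $b>0$ in the operator norm of $X_m^s$. So \eqref{E:Z} is a bounded perturbation of a unitary evolution and can be solved in both time directions. We denote by $S(\tau,\tau_0)$ the resulting evolution operator for $W$. As $\delta$ and $\delta_1$ are bounded, Gronwall's inequality gives
\begin{equation}\label{E:short}
\|S(\tau,\tau_0)\|_{X^s_m\to X^s_m}\le C_{m,s,T}\qquad\text{for }\tau,\tau_0\le0,\ |\tau-\tau_0|\le T .
\end{equation}

The averaging rests on the following classical estimate. We include its proof, which is the Plancherel argument used for local smoothing in \cite{KPV91}.

\begin{lemma}\label{L:local}
For $\chi\in C_c^\infty(\R^2)$ and $Z\in H^s$,
\[
\int_\R\|\chi e^{rJ}(I-\Pi)Z\|_s^2\,dr\le C_{\chi,s}\|Z\|_s^2 .
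\]
\end{lemma}

\begin{proof}
The symbol of $J$ has the eigenvalues $0$ and $\pm i|\xi|$, with orthogonal eigenprojections, and derivatives commute with $J$. It is therefore enough to treat $s=0$ and the scalar function $e^{ir|D|}\phi$. Split $\hat\phi$ into four pieces, supported in $\{\xi_1\ge|\xi_2|\}$ and in its rotations by multiples of $\frac\pi2$. On the first sector the map $\xi\mapsto(|\xi|,\xi_2)$ is injective, with Jacobian $\xi_1/|\xi|\ge2^{-1/2}$. For this piece, Plancherel's theorem in $(r,y_2)$ gives
\[
\sup_{y_1}\iint|e^{ir|D|}\phi(y_1,y_2)|^2\,dy_2\,dr\le C\|\phi\|_{L^2}^2 .
\]
Now integrate over a bounded interval of $y_1$. The other pieces are treated in the same way.
\end{proof}

The next proposition plays the role of the linearized averaging theorem of \cite{LZ11}. It is important that the convergence holds in operator norm.

\begin{prop}\label{P:avg}
Fix $m\in\mathbb Z$, $s\ge1$ and $T>0$. On $X^s_m$ there is a factorization $S(\tau_0+T,\tau_0)=GM$ such that, as $\tau_0\to-\infty$ and uniformly in $Z_0$,
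\begin{align}
\|\Pi MZ_0-e^{T\CL}\Pi Z_0\|_s&\le o(1)\|Z_0\|_s,\label{E:slow}\\
\|(I-\Pi)MZ_0\|_s&\le\|(I-\Pi)Z_0\|_s+o(1)\|Z_0\|_s.\label{E:fast}
\end{align}
Moreover, for every bounded operator $P$ of finite rank on $X^s_m$,
\begin{equation}\label{E:G}
\|G\|\to1,\qquad \|GP-P\|+\|PG-P\|\to0 .
\end{equation}
\end{prop}

\begin{proof}
Let $Z$ solve \eqref{E:Z} on $I_0=[\tau_0,\tau_0+T]$ with $Z(\tau_0)=Z_0$. Define $MZ_0=Z(\tau_0+T)$, and let $G$ be the value of $(hD_b)^{-1}$ at $\tau_0+T$. By (A2), $b$ and $h$ tend to $1$ uniformly on $I_0$, and $\ep_*=\sup_{I_0}\ep/b$ tends to $0$. We have $\|Z(\tau)\|_s\le C\|Z_0\|_s$ on $I_0$.

Choose a radial $\chi\in C_c^\infty$ which equals $1$ near the support of $U(\cdot/b)$ for all $b\in[\frac12,2]$. With $E(\tau,\tau')=\exp\big(J\int_{\tau'}^\tau b/\ep\big)$, the acoustic part $Z^a=(I-\Pi)Z$ satisfies
\[
Z^a(\tau)=E(\tau,\tau_0)(I-\Pi)Z_0+\int_{\tau_0}^\tau E(\tau,\tau')(I-\Pi)(B_bZ)(\tau')\,d\tau' .
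\]
By Lemma \ref{L:local} and the substitution $r=\int_{\tau'}^\tau b/\ep$, for all $\tau'\in I_0$ and $Y\in H^s$,
\[
\int_{I_0}\|\chi E(\tau,\tau')(I-\Pi)Y\|_s^2\,d\tau\le C\ep_*\|Y\|_s^2 .
\]
The Cauchy--Schwarz inequality and Fubini's theorem now give
\begin{equation}\label{E:mean}
\int_{I_0}\|\chi Z^a\|_s\,d\tau\le C\ep_*^{1/2}\|Z_0\|_s .
\end{equation}
Since $\Pi J=0$, the incompressible part satisfies
\[
\p_\tau\Pi Z=\CL\Pi Z+\Pi(B_b-B)Z+\Pi B(\chi Z^a).
\]
The last two terms are $o(1)\|Z_0\|_s$ in $L^1(I_0,H^s)$, which proves \eqref{E:slow}. Next, $E$ is unitary and the inner product is local, so
\[
\frac d{d\tau}\|Z^a\|_s^2=2\re\langle B_bZ,Z^a\rangle_s=2\re\langle B_bZ,\chi Z^a\rangle_s .
\]
Integrating and using \eqref{E:mean}, we obtain \eqref{E:fast}.

Finally, the explicit form of $G$ shows that $\|G\|\to1$ and $G\to I$ strongly. Then also $G^*\to I$ strongly, because
\[
\|G^*Y-Y\|_s^2\le(\|G\|^2+1)\|Y\|_s^2-2\re\langle Y,GY\rangle_s\to0 .
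\]
For $P$ of finite rank, these two strong limits imply \eqref{E:G}.
\end{proof}

\section{Unstable solutions}\label{S:unst}

In this section we prove Theorem \ref{T:unst}. Hypotheses (A1) and (A2) are assumed throughout.

\subsection{The limit operator}

\begin{lemma}\label{L:spec}
Let $m\in\mathbb Z$ and $s\ge1$. In the half plane $\re z>0$, the spectrum of $\CL$ on $\Pi X^s_m$ consists of isolated eigenvalues of finite algebraic multiplicity. These eigenvalues and their generalized eigenspaces do not depend on $s$. Let $\Lambda_m$ be their largest real part, with $\Lambda_m=0$ if there are none. Then
\[
0<\Lambda:=\sup_m\Lambda_m<\infty .
\]
\end{lemma}

\begin{proof}
We identify $(0,v)$ with $v$ and take $\chi$ as above. Suppose $\re z>0$ and $(z-\CL)v=\phi$. Taking the curl, we find
\begin{equation}\label{E:curl}
(z+imA)\curl v=\curl\phi-v\cdot\nabla\Omega .
\end{equation}
The function $(z+imA)^{-1}$ is bounded together with all its derivatives. By \eqref{E:Bm} we also have $|z|\|v\|_0\le\|\phi\|_0+C\|\chi v\|_0$. Since $\dv v=0$, it follows that
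\[
\|v\|_s\le C\big(\|v\|_0+\|\curl v\|_{s-1}\big)\le C_z\big(\|(z-\CL)v\|_s+\|\chi v\|_{s-1}\big).
\]
The map $v\mapsto\chi v$ is compact from $H^s$ to $H^{s-1}$. Hence $z-\CL$ has closed range and finite dimensional kernel. It is invertible for large $z$, so it is Fredholm of index zero on the whole half plane, and the analytic Fredholm theorem gives the first assertion. By \eqref{E:curl}, if $v\in H^s$ and $\phi\in H^{s+1}$, then $v\in H^{s+1}$. Thus all generalized eigenfunctions lie in $H^\infty$, which gives the second assertion.

If $\CL v=zv$, then $\re z\,\|v\|_0^2=-\re\langle v\cdot\nabla U,v\rangle_0$. Therefore $\Lambda\le\|\nabla U\|_{L^\infty}$.

The operator in Theorem \ref{T:V} commutes with rotations and vanishes on radial functions. So it has an eigenfunction $\eta$, with an eigenvalue $z$ of positive real part, such that $\p_\theta\eta=im\eta$ for some $m\neq0$. This $\eta$ vanishes outside the support of $U$ and has mean zero, so $v=\nabla^\perp\Delta^{-1}\eta$ belongs to $\Pi X^1_m$. The field $(z-\CL)v\in L^2$ has zero curl and zero divergence, and therefore vanishes. Hence $\Lambda>0$.
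\end{proof}

We now fix
\[
\mu=\tfrac34\Lambda,\qquad\mu'=\tfrac54\Lambda,\qquad\text{and }m_0\text{ with }\Lambda_{m_0}>\mu .
\]

\subsection{The linearized flow on a half line}

\begin{prop}\label{P:upper}
For all $m\in\mathbb Z$, $s\ge1$ and $\tau'\le\tau\le0$,
\[
\|S(\tau,\tau')\|_{X^s_m\to X^s_m}\le C_{m,s}e^{\mu'(\tau-\tau')} .
\]
\end{prop}

\begin{proof}
The operator $\CL$ is bounded, and its spectrum lies in $\re z\le\Lambda<\mu'$. We can thus choose $T$ with $\|e^{T\CL}\|+1\le\frac12e^{\mu'T}$. By Proposition \ref{P:avg}, $\|S(\tau_0+T,\tau_0)\|\le e^{\mu'T}$ for all sufficiently negative $\tau_0$. Iterate this bound. The part of $[\tau',\tau]$ which is not covered has bounded length, and there we use \eqref{E:short}.
\end{proof}

\begin{prop}\label{P:grow}
The linearization of \eqref{E:W} has a real solution $W_1$, with values in $X^s_{m_0}+X^s_{-m_0}$ for every $s$, such that
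\[
\|W_1(\tau)\|_s\le C_se^{\mu\tau},\qquad\|W_1(\tau)\|_1\ge C^{-1}e^{\mu'\tau}\qquad\text{for }\tau\le0 .
\]
\end{prop}

\begin{proof}
We work in the mode $m_0$. Choose $\mu_1\in(\mu,\Lambda_{m_0})$ so that no eigenvalue of $\CL$ has real part in $[\mu_1,\Lambda_{m_0})$. Let $P$ be $\Pi$ followed by the Riesz projection of the finitely many eigenvalues with real part $\Lambda_{m_0}$. By Lemma \ref{L:spec}, its range $F\subset H^\infty$ is finite dimensional, and the projection on $X^s_{m_0}$ is the restriction of the one on $X^1_{m_0}$. In particular
\begin{equation}\label{E:P}
\|PZ\|_s\le C_s\|Z\|_1 .
\end{equation}
Given $s\ge1$, choose $T=T_s$ so large that
\[
\|e^{T\CL}Z\|_s\ge2e^{\mu_1T}\|Z\|_s\quad\text{for }Z\in F,\qquad \|e^{T\CL}(\Pi-P)\|+1\le\tfrac12e^{\mu_1T}.
\]
Write $S=S(\tau_0+T,\tau_0)=GM$. By \eqref{E:G}, we have $PS=PM+o(1)$ and $(I-P)S=G(I-P)M+o(1)$ in operator norm. Hence \eqref{E:slow} and \eqref{E:fast} yield
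\begin{align*}
\|PSZ\|_s&\ge2e^{\mu_1T}\|PZ\|_s-o(1)\|Z\|_s,\\
\|(I-P)SZ\|_s&\le\tfrac12e^{\mu_1T}\|(I-P)Z\|_s+o(1)\|Z\|_s .
\end{align*}
Consider the cone $\mathcal C_s=\{Z:\|(I-P)Z\|_s\le\|PZ\|_s\}$, on which $\|Z\|_s\le2\|PZ\|_s$. We conclude that there is $\tau_s\le0$ such that, whenever $\tau_0+T\le\tau_s$,
\begin{equation}\label{E:cone}
S\,\mathcal C_s\subset\mathcal C_s,\qquad\|PSZ\|_s\ge e^{\mu_1T}\|PZ\|_s\quad\text{for }Z\in\mathcal C_s .
\end{equation}

Fix $e_0\in F\setminus\{0\}$, which lies in every $\mathcal C_s$. Let $Y_n(\tau)$ be the positive multiple of $S(\tau,-nT_1)e_0$ with $\|Y_n(0)\|_1=1$. For fixed $s$ and large $n$, consider the times $-nT_1+kT_s$, $k\ge0$, which do not exceed $\tau_s$. Let $\hat\tau\in(\tau_s-T_s,\tau_s]$ be the last of them. At each such time $\tau$, by \eqref{E:cone}, \eqref{E:P} and \eqref{E:short},
\[
\|Y_n(\tau)\|_s\le2e^{\mu_1(\tau-\hat\tau)}\|PY_n(\hat\tau)\|_s\le C_se^{\mu\tau}.
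\]
By \eqref{E:short}, the bound $\|Y_n(\tau)\|_s\le C_se^{\mu\tau}$ extends to all $\tau\in[-nT_1,0]$, with $C_s$ independent of $n$. For $s=1$ the time $\hat\tau$ does not depend on $n$, and
\[
1=\|Y_n(0)\|_1\le C\|Y_n(\hat\tau)\|_1\le2C\|PY_n(\hat\tau)\|_1 .
\]

Pass to a subsequence along which $Y_n(0)$ converges weakly in every $H^s$. Then $Y_n(\tau)=S(\tau,0)Y_n(0)$ converges weakly for each $\tau$ to a solution $Y(\tau)$, and $\|Y(\tau)\|_s\le C_se^{\mu\tau}$. Since $P$ has finite rank, $PY(\hat\tau)\ne0$. The equation has real coefficients, so the real or the imaginary part of $Y$ is a nonzero real solution. Call it $W_1$. The lower bound follows from Proposition \ref{P:upper}, which gives $0<\|W_1(0)\|_1\le Ce^{-\mu'\tau}\|W_1(\tau)\|_1$.
\end{proof}

\subsection{Existence and smoothness of nonlinear solutions}

The constants in Proposition \ref{P:upper} depend on $m$, and $N$ loses a derivative. For these reasons we iterate the Lyapunov--Perron integral only finitely many times, and control the remainder by the following cruder estimate.

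\begin{lemma}\label{L:energy}
There are constants $K_0\le K_4\le K_5\le\cdots$ with the following properties.
\begin{enumerate}
\item Let $s\ge4$. Let $W$ be a real $H^\infty$ solution of \eqref{E:W}, and let $\wt W$ be a real $H^\infty$ solution of \eqref{E:W} with an additional term $R$ on the right side. As long as $\|W\|_s\le2$ and $\|\wt W\|_{s+1}\le1$,
\[
\frac d{d\tau}\|W-\wt W\|_s\le K_s\|W-\wt W\|_s+\|R\|_s .
\]
\item If $W$ and $\wt W$ are real solutions of \eqref{E:W} with $\|W\|_3,\|\wt W\|_3\le2$, then
\[
\Big|\frac d{d\tau}\|W-\wt W\|_0\Big|\le K_0\|W-\wt W\|_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $D=(Q_D,V_D)=W-\wt W$ satisfies
\begin{align*}
\p_\tau D={}&\ep^{-1}JD+(\delta\,y\cdot\nabla-\delta_1)D+\big[g(\tau,Q)J-(U+V)\cdot\nabla\big]D\\
&-(0,V_D\cdot\nabla U)-V_D\cdot\nabla\wt W+\big(g(\tau,Q)-g(\tau,\wt Q)\big)J\wt W-R .
\end{align*}
The singular term contributes nothing to $\frac d{d\tau}\|D\|_s^2$. In the physical variables, the norm is
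\[
\|W\|_s^2=\sum_{|\beta|\le s}\ep^{-2}\ell^{2|\beta|-2}\|\p_x^\beta\wt w\|_{L^2}^2 .
\]
The second term accounts for the derivatives of these weights, so it contributes at most $C_s\|D\|_s^2$.

The bracket is a first order operator with symmetric coefficient matrices. By Moser's inequality and the bounds on $g$, these matrices are bounded in $H^s\subset W^{1,\infty}$ uniformly in $\tau$. Integration by parts and the commutator estimate $\|[\p^\beta,a]\nabla D\|_0\le C_s\|a\|_s\|D\|_s$, $|\beta|\le s$, bound its contribution by $C_s\|D\|_s^2$. Since $H^s$ is an algebra, the first three terms on the second line have norm at most $C_s\|D\|_s$. This proves (1). For (2), the same computation in $L^2$ uses only the $W^{1,\infty}$ norms of $W$ and $\wt W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unst}]
The Taylor expansion of $N$ at $W=0$ is given by the multilinear maps
\begin{align*}
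N_2(Y_1,Y_2)&=-V_1\cdot\nabla Y_2+c'(0)Q_1JY_2,\\
N_k(Y_1,\dots,Y_k)&=\frac{\ep^{k-2}c^{(k-1)}(0)}{(k-1)!}\,Q_1\cdots Q_{k-1}JY_k,\qquad k\ge3,
\end{align*}
where $Y_i=(Q_i,V_i)$. For $s\ge2$ they are bounded from $(H^{s+1})^k$ to $H^s$, uniformly in $\tau$. They commute with rotations, so the angular modes of their arguments add. Starting from the solution $W_1$ of Proposition \ref{P:grow}, define for $j\ge2$
\[
W_j(\tau)=\int_{-\infty}^\tau S(\tau,\tau')\sum_{k=2}^j\ \sum_{j_1+\dots+j_k=j}N_k(W_{j_1},\dots,W_{j_k})(\tau')\,d\tau' .
\]
By induction, $W_j$ is real, contains only the modes $|m|\le j|m_0|$, and satisfies $\|W_j(\tau)\|_s\le C_{j,s}e^{j\mu\tau}$ for all $s$. Indeed, Proposition \ref{P:upper} bounds the integrand by $C_{j,s}e^{\mu'(\tau-\tau')}e^{j\mu\tau'}$, and $j\mu>\mu'$.

For $|\kappa|\le1$ let $\wt W_n=\sum_{j=1}^n\kappa^jW_j$. When $\wt W_n$ is inserted in \eqref{E:W}, all terms of degree at most $n$ in $\kappa$ cancel. By Taylor's formula for $g$, the residual $R_n$ satisfies
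\begin{equation}\label{E:res}
\|R_n(\tau)\|_s\le C'_{n,s}e^{(n+1)\mu\tau},\qquad\tau\le0 .
\end{equation}

Fix $s\ge4$, and let $n=n_s$ be the least positive integer with $(n+1)\mu\ge K_s+1$. Choose $\tau'_s\le0$, independent of $\kappa$, such that
\[
\|\wt W_n(\tau)\|_{s+1}\le1,\qquad C'_{n,s}e^{(n+1)\mu\tau}\le\tfrac12\qquad\text{for }\tau\le\tau'_s .
\]
For $a<\tau'_s$, let $W^{[a]}$ solve \eqref{E:W} with $W^{[a]}(a)=\wt W_n(a)$. We apply to \eqref{E:sym} the classical theory of symmetric hyperbolic systems \cite{Ka75,Ma84}: the solution exists locally, and it continues, keeping the Sobolev regularity of its data, as long as its $H^3$ norm stays bounded. While $\|W^{[a]}\|_s\le2$ and $\tau\le\tau'_s$, Lemma \ref{L:energy}(1) and \eqref{E:res} give
\begin{equation}\label{E:close}
\|W^{[a]}(\tau)-\wt W_n(\tau)\|_s\le\int_a^\tau e^{K_s(\tau-\tau')}\|R_n(\tau')\|_s\,d\tau'\le C'_{n,s}e^{(n+1)\mu\tau}.
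\end{equation}
This implies $\|W^{[a]}\|_s\le\frac32$. Hence $W^{[a]}$ exists, and \eqref{E:close} holds, on all of $[a,\tau'_s]$.

For $a'<a\le\tau\le\tau'_s$, Lemma \ref{L:energy}(2) and \eqref{E:close} at time $a$ give
\[
\|W^{[a']}(\tau)-W^{[a]}(\tau)\|_0\le C'_{n,s}e^{K_0(\tau-a)}e^{(n+1)\mu a},
\]
and the right side tends to $0$ as $a\to-\infty$. By interpolation, $W^{[a]}$ converges in $H^{s-1}$, locally uniformly in $\tau$. The limit $W^{\kappa,s}$ solves \eqref{E:W} on $(-\infty,\tau'_s]$ and satisfies the bound in \eqref{E:close}.

Put $W^\kappa=W^{\kappa,4}$ and $\tau_*=\tau'_4$. For $s>4$ we have $n_s\ge n_4$, so
\[
\|W^{\kappa,s}(\tau)-W^\kappa(\tau)\|_0\le C_se^{(n_4+1)\mu\tau}.
\]
Since $(n_4+1)\mu>K_0$, Lemma \ref{L:energy}(2) shows that these two solutions coincide wherever both are defined. Thus $W^\kappa(\tau)\in H^s$ for very negative $\tau$, and this regularity persists up to $\tau_*$. Finally, \eqref{E:close} and the bounds on $W_j$ for $j\ge2$ give $\|W^\kappa-\kappa W_1\|_s\le C_se^{2\mu\tau}$.
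\end{proof}

\section{Non-uniqueness for a gas at rest}\label{S:branch}

In this section we assume $\int_1^\infty dq/\Theta(q)<\infty$ and prove Theorem \ref{T:main}(2). The vortex has to expand slowly compared with its rotation, and yet grow from a point in finite physical time. The convergence of the integral makes these two requirements compatible.

\subsection{Choice of the scales}

We first replace $\Theta$ by a regular function. For $L\ge2$ define $\omega(L)$ by
\[
\frac1{\omega(L)}=\int_1^\infty\frac{q\,dq}{\Theta(q)(q+L)^2}.
\]

\begin{lemma}\label{L:omega}
The function $\omega$ is smooth and positive, and
\[
\int_2^\infty\frac{dL}{\omega(L)}<\infty,\qquad\omega(L)\le11\,\Theta(L),\qquad0\le\frac{\omega'(L)}{\omega(L)}\le\frac2L .
\]
Moreover, $|\omega^{(k)}(L)|\le C_k\omega(L)\le C'_kL^2$ for all $k\ge0$, and
\begin{equation}\label{E:sup}
\sup_{L\ge2}\omega(L)e^{-2L/q}\le11\,\Theta(q)\qquad\text{for }q\ge2 .
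\end{equation}
\end{lemma}

\begin{proof}
By Fubini's theorem, $\int_2^\infty dL/\omega\le\int_1^\infty dq/\Theta$. Keeping only $q\in[L/2,L]$ in the definition, we find $1/\omega(L)\ge3/(32\Theta(L))$. Differentiation under the integral sign gives the bounds on the derivatives. The bound on $\omega'/\omega$ implies $\omega(L)\le(L/q)^2\omega(q)$ for $L\ge q\ge2$, and in particular $\omega\le CL^2$. As $r^2e^{-2r}\le1$ for $r\ge0$, this proves \eqref{E:sup} for $L\ge q$. For $L\le q$ we use $\omega(L)\le\omega(q)$.
\end{proof}

Let $t_0=(\int_2^\infty dL/\omega)^{1/2}$. For $0<t\le t_0$, define $L(t)\ge2$ and the scales by
\[
\int_{L(t)}^\infty\frac{dL'}{\omega(L')}=t^2,\qquad\ell=e^{-L},\qquad\ep=\ell\,\omega(L),\qquad\tau=-\int_t^{t_0}\omega(L(t'))\,dt' .
\]
Then $dt=(\ell/\ep)\,d\tau$ and $dL/dt=-2t\omega$. As $t\to0$ we have $L\to\infty$. Since $d\tau=-dL/(2t)$, we also have $\tau\to-\infty$. Moreover,
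\[
\ep\le CL^2e^{-L},\qquad\delta=2t,\qquad\delta_1=2t\,(1-\omega'/\omega).
\]
So (A2) holds. From $d\ell/dt=2t\ep$ we also obtain $\ell=o(t^2)$.

\subsection{Proof of Theorem \ref{T:main}(2)}

Let $f$ be given by \eqref{E:force}, and let $w^\kappa$ be given by \eqref{E:ansatz} and Theorem \ref{T:unst}. Choose $t_*<\frac14$ so small that $\tau(t_*)\le\tau_*$. We have $\|w^\kappa\|_{L^\infty}\le C\ep$ uniformly in $\kappa$. After decreasing $t_*$, the component $\sigma^\kappa$ therefore stays in a compact interval on which $c$ was not modified. We obtain smooth solutions $(\rho^\kappa,u^\kappa)$ of \eqref{E:euler} for $0<t\le t_*$. As $\rho$ is a smooth function of $\sigma$, it is enough to estimate $w^\kappa$.

\medskip
\noindent{\bf The solutions are distinct.} For $\kappa\ne\kappa'$,
\[
\|W^\kappa(\tau)-W^{\kappa'}(\tau)\|_1\ge C^{-1}|\kappa-\kappa'|e^{\mu'\tau}-Ce^{2\mu\tau}.
\]
Since $\mu'<2\mu$, the right side is positive for very negative $\tau$. By Lemma \ref{L:energy}(2), the two solutions then differ at every $t\in(0,t_*]$.

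\medskip
\noindent{\bf Regularity of the solutions.} The profile $(0,U)+W^\kappa$ is bounded in $H^3$, hence in $W^{1,q}$ uniformly for $2\le q\le\infty$. By scaling,
\[
\|w^\kappa(t)\|_{W^{1,q}}\le C\omega(L)e^{-2L/q},\qquad\|w^\kappa(t)\|_{H^s}\le C\omega(L)e^{-(2-s)L}\quad(0\le s<2),
\]
with $C$ independent of $q$. By \eqref{E:sup}, the first norm is at most $C\Theta(q)$. For fixed $q<\infty$ and $s<2$, both norms tend to $0$ as $t\to0$. Together with Morrey's embedding, this proves the statement about the solutions in (b).

\medskip
\noindent{\bf Regularity of the force.} By \eqref{E:force},
\[
f(t,x)=\ell\omega^2\big(\delta_1U-\delta\,y\cdot\nabla U+U\cdot\nabla U\big)(x/\ell).
\]
By Lemma \ref{L:omega} and $dL/dt=-2t\omega$, each time derivative costs at most a factor $CL^2$. Thus $\p_t^kf=\ell F_k(t,x/\ell)$, where $F_k(t,\cdot)$ is supported in a fixed ball and has $C^2$ norm at most $C_kL^{2k+4}$. Consequently
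\[
\|\p_t^kf\|_{W^{1,q}}\le C_kL^{2k+4}e^{-2L/q},\qquad\|\p_t^kf\|_{H^s}\le C_kL^{2k+4}e^{-(2-s)L}.
\]
All these norms tend to $0$ as $t\to0$. So the extension of $f$ by zero is smooth in time with values in each space $E$, which completes (b).

\medskip
\noindent{\bf Support.} Decrease $t_*$ again, so that $|u^\kappa|+c(\sigma^\kappa)\le2$, and so that $\bar u$ and $f$ are supported in $|x|\le t$. For $|x|>t$ we then have $w^\kappa=\wt w^\kappa$. Omitting $\kappa$, we obtain there from \eqref{E:sym}
\[
\p_t|w|^2+\dv\big(|w|^2u+2c(\sigma)\sigma u\big)=|w|^2\dv u+2\sigma u\cdot\nabla c(\sigma).
\]
The flux has modulus at most $2|w|^2$. Hence $e(t)=\int_{|x|>2t}|w|^2dx$ satisfies $e'\le C\|\nabla\wt w\|_{L^\infty}e$. Now $e(0+)=0$, and
\[
\int_0^{t_*}\|\nabla\wt w\|_{L^\infty}dt\le C\int_{-\infty}^{\tau_*}e^{\mu\tau}d\tau<\infty .
\]
It follows that $e\equiv0$. The solutions and the force are smooth for $t>0$ and trivial near every point $(0,x)$ with $x\ne0$. This proves (a).

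\medskip
\noindent{\bf The equations at the origin.} The conservation laws \eqref{E:euler} and the energy identity hold classically away from $(0,0)$, and all densities, fluxes and sources are bounded. Multiply a test function by a cutoff which vanishes on the space-time ball of radius $r$ about the origin and equals $1$ outside the ball of radius $2r$. The resulting error in the weak formulation is $O(r^2)$. Letting $r\to0$ shows that all these identities hold in distributions. Thus the $(\rho^\kappa,u^\kappa)$ are $\Theta$-solutions and satisfy (c).

Finally, their supports lie in $|x|\le2t_*<\frac12$. They can therefore be periodized, and then extended to $\T^d$ with $u_j=f_j=0$ for $j\ge3$. This does not change the $L^q$ norms of their gradients. \qed

\section{Appendix}

We prove Theorem \ref{T:main}(1) by applying the argument of Yudovich \cite{Yu95} to the symmetric form of the equations.

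For a $\Theta$-solution, \eqref{E:euler} shows that $\p_t(\rho,\rho u)\in L^1_tL^2$. The chain rule therefore applies, and $w\in L^\infty_tH^1\cap W^{1,1}_tL^2$ solves \eqref{E:sym} with the unmodified function $c$. Let $w^1$ and $w^2$ be two such solutions with the same initial value. Their difference $D=w^1-w^2$ satisfies
\[
\p_tD+u^1\cdot\nabla D-c(\sigma^1)JD=-(u^1-u^2)\cdot\nabla w^2+\big(c(\sigma^1)-c(\sigma^2)\big)Jw^2 .
\]
Put $e(t)=\|D(t)\|_{L^2}^2$. Integrating by parts, and using H\"older's inequality and the boundedness of $D$, we obtain for all $q\ge2$
\[
e'\le C\int\big(|\nabla w^1|+|\nabla w^2|\big)|D|^2dx\le C\,\Theta(q)\,e^{1-1/q},
\]
with $C$ independent of $q$. Where $0<e\le\exp(-2)$, take $q=\log(1/e)$. This gives
\[
e'\le C\,e\,\Theta(\log(1/e)).
\]
Since $e(0)=0$ and
\[
\int_0^{\exp(-2)}\frac{dr}{r\,\Theta(\log(1/r))}=\int_2^\infty\frac{dq}{\Theta(q)}=\infty,
\]
Osgood's lemma yields $e\equiv0$. \qed

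\begin{thebibliography}{FGSW17}

\bibitem[ABC22]{ABC22} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem[ABC+24]{ABC24} D. Albritton, E. Bru\'e, M. Colombo, C. De Lellis, V. Giri, M. Janisch, H. Kwon, \emph{Instability and Non-uniqueness for the 2D Euler Equations, after M. Vishik}, Ann. of Math. Studies 219, Princeton Univ. Press, 2024.

\bibitem[BJL21]{BJL21} A. Bressan, Y. Jiang, H. Liu, Numerical study of non-uniqueness for 2D compressible isentropic Euler equations, \emph{J. Comput. Phys.} 445 (2021), 110588.

\bibitem[CFMS]{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera, A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation, arXiv:2404.15995.

\bibitem[CDK15]{CDK15} E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, \emph{Comm. Pure Appl. Math.} 68 (2015), 1157--1190.

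\bibitem[Da79]{Da79} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979), 167--179.

\bibitem[DS10]{DS10} C. De Lellis, L. Sz\'ekelyhidi, On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem[Di79]{Di79} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979), 137--188.

\bibitem[El06]{El06} V. Elling, A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence, \emph{Math. Comp.} 75 (2006), 1721--1733.

\bibitem[FGJ19]{FGJ19} E. Feireisl, S. S. Ghoshal, A. Jana, On uniqueness of dissipative solutions to the isentropic Euler system, \emph{Comm. Partial Differential Equations} 44 (2019), 1285--1298.

\bibitem[FGSW17]{FGSW17} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, E. Wiedemann, Regularity and energy conservation for the compressible Euler equations, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 1375--1395.

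\bibitem[GK22]{GK22} V. Giri, H. Kwon, On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations, \emph{Arch. Ration. Mech. Anal.} 245 (2022), 1213--1283.

\bibitem[Gr00]{Gr00} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.

\bibitem[Ka75]{Ka75} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Rational Mech. Anal.} 58 (1975), 181--205.

\bibitem[KPV91]{KPV91} C. E. Kenig, G. Ponce, L. Vega, Oscillatory integrals and regularity of dispersive equations, \emph{Indiana Univ. Math. J.} 40 (1991), 33--69.

\bibitem[KM81]{KM81} S. Klainerman, A. Majda, Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, \emph{Comm. Pure Appl. Math.} 34 (1981), 481--524.

\bibitem[LZ11]{LZ11} N. Lu, C. Zeng, Normally elliptic singular perturbations and persistence of homoclinic orbits, \emph{J. Differential Equations} 250 (2011), 4124--4176.

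\bibitem[Ma84]{Ma84} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem[Uk86]{Uk86} S. Ukai, The incompressible limit and the initial layer of the compressible Euler equation, \emph{J. Math. Kyoto Univ.} 26 (1986), 323--331.

\bibitem[Vi18]{Vi18} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem[Yu95]{Yu95} V. I. Yudovich, Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid, \emph{Math. Res. Lett.} 2 (1995), 27--38.

\end{thebibliography}

\end{document}
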